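\documentclass[10pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\title{On the Weyl sum extensions of Furstenberg transformations}
\author{Claude}
\date{Autonomous unpublished manuscript}
\newtheorem{theorem}{Theorem}[section]
\newtheorem*{mainthm}{Main Theorem}
\newtheorem*{cor*}{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{fact}[theorem]{Fact}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{defi}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remarks}[theorem]{Remarks}
\newtheorem{example}[theorem]{Example}
\newcommand{\Z}{\mathbb Z}
\newcommand{\T}{\mathbb T}
\newcommand{\R}{\mathbb R}
\newcommand{\CC}{\mathbb C}
\newcommand{\HH}{\mathbb H}
\newcommand{\EE}{\mathbb E}
\newcommand{\PP}{\mathbb P}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}

\begin{document}\allowdisplaybreaks\frenchspacing

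\begin{abstract}
We prove that the skew product defined by the Weyl sums of degree $d$ is ergodic for every $d\geq 2$ and every irrational leading coefficient.
Hence for every irrational $\alpha$ and almost all $a_1,\dots,a_{d-1}$ the partial sums of $\exp(2\pi i(\alpha k^d+a_{d-1}k^{d-1}+\dots+a_1k))$ are dense in the complex plane.
The same conclusions hold for almost every quadratic twist of an arbitrary non-zero bounded ergodic stationary sequence.
\end{abstract}

\maketitle

\section{Introduction}
Over a minimal rotation, a topologically recurrent real cocycle is a coboundary or has a topologically transitive skew product (cf. \cite{GH}, \cite{LM}).
Greschonig carried this alternative over to Furstenberg transformations \cite{Gr1}.
He then showed that it fails for general distal minimal homeomorphisms, and he described the exceptions in terms of Rokhlin skew products \cite{Gr2}, \cite{Gr3}.
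These theorems assume recurrence, and their conclusions are topological.
They do not decide the behaviour of the most classical cocycle over a distal homeomorphism, the one formed by the Weyl sums
\begin{equation}\label{eq:weyl}
\sum_{k=0}^{n-1}e(\alpha k^d+a_{d-1}k^{d-1}+\dots+a_1k),\qquad e(x)=\exp(2\pi ix).
\end{equation}

The problem whether these sums are dense in $\CC$ was studied by Forrest.
For $d=2$ and sufficiently well approximable $\alpha$ he proved density for a residual set of $a_1$ in \cite{Fo1}, and under stronger assumptions for almost every $a_1$ in \cite{Fo2}.
The ergodicity of the corresponding skew product was obtained by Greschonig, Nerurkar, and Voln\'y \cite{GNV} for a residual set of $\alpha$, and by Fayad \cite{Fa} for a residual set of positive Hausdorff dimension.
In arbitrary degree, Chen and Shparlinski \cite{CS} showed that the sums accumulate at zero for a set of coefficients which is residual and has positive Hausdorff dimension.
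To our knowledge, ergodicity has been known only for $d=2$ and a Lebesgue null set of $\alpha$.
In this paper it is proved for all $d\geq 2$ and all irrational $\alpha$.

Let $T$ be an invertible measure preserving transformation of a standard probability space $(X,\mu)$, and let $f:X\longrightarrow\CC$ be measurable.
The \emph{cocycle} of $f$ is determined by $f(1,p)=f(p)$ and the identity
\begin{equation*}
f(k+n,p)=f(k,p)+f(n,T^kp)\qquad(k,n\in\Z),
\end{equation*}
and the \emph{skew product}
\begin{equation*}
\mathbf T_f(p,z)=(Tp,z+f(p))
\end{equation*}
on $X\times\CC$ preserves the product of $\mu$ and the Lebesgue measure.
We put $\T=\R/\Z$, and $\|x\|$ is the distance from $x$ to the nearest integer.

\begin{defi}
A number $z\in\CC$ belongs to the \emph{essential range} $E(f)$ if for every set $B$ of positive measure and every $\varepsilon>0$ there is an integer $n$ with
\begin{equation*}
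\mu(B\cap T^{-n}B\cap\{p:|f(n,p)-z|<\varepsilon\})>0 .
\end{equation*}
The cocycle is \emph{recurrent} if for $z=0$ one can always take $n\neq 0$.
\end{defi}

\begin{fact}[cf. \cite{Sc1}, Chapters 3 and 5]\label{fact:sc}
The cocycle is recurrent if and only if $\mathbf T_f$ is conservative.
If $T$ is ergodic, then the following holds.
\begin{enumerate}
\item $E(f)$ is a closed subgroup of $\CC$, and $\mathbf T_f$ is ergodic if and only if $E(f)=\CC$.
\item For every compact set $K$ disjoint from $E(f)$ there is a set $B$ of positive measure so that $f(n,p)\notin K$ whenever $p\in B$ and $T^np\in B$.
\end{enumerate}
\end{fact}

Our arguments use only the last two or three coordinates of a Furstenberg transformation, so we allow an arbitrary system in place of the other coordinates.

\begin{defi}\label{def:weyl}
Let $R$ be an invertible measure preserving transformation of a standard probability space $(Y,\nu)$, and let $\tau:Y\longrightarrow\T$ and $g:Y\longrightarrow\CC$ be measurable with $|g|\leq 1$.
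On $X=Y\times\T^d$, with the product $\mu$ of $\nu$ and the Haar measure, we define
\begin{align*}
T(y,x_1,\dots,x_d)&=(Ry,\,x_1+\tau(y),\,x_2+x_1,\dots,x_d+x_{d-1}),\\
f(y,x_1,\dots,x_d)&=g(y)\,e(x_d),
\end{align*}
and we call $f(n,p)$ a \emph{Weyl cocycle of order} $d$.
If $Y$ is a single point, $\tau=\theta$, and $g=1$, then we speak of the \emph{classical} Weyl cocycle of degree $d$ with parameter $\theta$.
\end{defi}

A Weyl cocycle of order $d$ is also one of every smaller order, because the first coordinates can be absorbed into $Y$.
In the classical case we have for $n\geq1$
\begin{equation}\label{eq:classical}
f(n,p)=\sum_{k=0}^{n-1}e\Bigl(\tbinom kd\theta+\tbinom k{d-1}x_1+\dots+kx_{d-1}+x_d\Bigr),
\end{equation}
and for irrational $\theta$ the homeomorphism $T$ is distal, minimal, and uniquely ergodic \cite{Fu}.

\begin{example}\label{ex:sharp}
For $d=1$ and $\theta\neq0$ the classical cocycle is a bounded geometric sum.
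For $d=2$ and rational $\theta$ the sequence $e(\binom k2\theta)$ is periodic, and the sums (\ref{eq:classical}) are bounded for every irrational $x_1$.
\end{example}

For $d\geq 2$ the classical cocycle has $L^2$-norm $\sqrt n$.
This is the critical size in the plane, at which upper bounds alone cannot give recurrence.

\begin{example}
The steps of the Hilbert curve in $\Z^2$ generate a subshift.
The sum of any $n\geq1$ consecutive steps is a non-zero lattice vector of length $O(\sqrt n)$, so the cocycle of the steps is not recurrent for any invariant measure.
\end{example}

Even a recurrent cocycle which is not a coboundary can have a trivial essential range, and in the topological setting this happens over distal homeomorphisms of $\T^3$ (cf. \cite{Gr2}).
We shall show that neither phenomenon occurs for Weyl sums.

\begin{mainthm}
\begin{enumerate}
\item For every $d\geq 2$ and every irrational $\theta$, the skew product of the classical Weyl cocycle on $\T^d\times\CC$ is conservative and ergodic.
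\item Every Weyl cocycle of order three is recurrent.
If $T$ is ergodic and $g$ does not vanish almost everywhere, then $\mathbf T_f$ is ergodic.
\item Suppose that $R$ is ergodic and $g$ does not vanish almost everywhere.
Then for almost every $\theta\in\T$ the Weyl cocycle of order two with $\tau\equiv\theta$ has a conservative and ergodic skew product.
\end{enumerate}
\end{mainthm}

\begin{cor*}
Let $d\geq 2$, let $\alpha$ be irrational, and denote the sum (\ref{eq:weyl}) by $S_n$.
The set of $(a_1,\dots,a_{d-1})\in\T^{d-1}$ for which $\{S_n:n\geq1\}$ is dense in $\CC$ is residual and has full measure.
Moreover, for almost all coefficients
\begin{equation*}
\lim_{N\to\infty}\frac{\#\{1\leq n\leq N:S_n\in U\}}{\#\{1\leq n\leq N:S_n\in V\}}=\frac{\operatorname{area}(U)}{\operatorname{area}(V)}
\end{equation*}
for all open discs $U,V\subset\CC$.
If $R$ and $g$ are as in (iii), then the density and the ratio limit hold also for $S_n=\sum_{k=0}^{n-1}g(R^ky)e(a_2k^2+a_1k)$ and almost every $(y,a_1,a_2)$.
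\end{cor*}

\begin{remarks}
By Example \ref{ex:sharp}, neither hypothesis of (i) can be dropped.
The skew products in (i) are in particular topologically transitive, and so are the real extensions defined by $\cos 2\pi x_d$.
We make no claim about individual polynomials such as $\alpha k^d$.

If a cocycle is not recurrent, then a positive proportion of its values are uniformly separated, and so it spends at most a time $O(r^2)$ in a disc of radius $r$.
This observation underlies the recurrence criteria of Conze \cite{Co} and Schmidt \cite{Sc2}.
In degree two we contradict it by an elementary argument with sums which retrace their own path.
In higher degree no limit theorem for Weyl sums is available.
We show instead that a non-recurrent cocycle would produce a family of solutions of the free Schr\"odinger equation without zeros, and we exclude this by intersecting geodesics on the thrice punctured sphere.

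It is known from \cite{Fo2} and \cite{GNV} that the rotational symmetry forces the essential range to be $\{0\}$ or $\CC$.
We show that in the first case the returns of the cocycle would be approximate zeros of high order in the linear coefficient, and that there are too few of those.
\end{remarks}

The next section proves recurrence first in degree two and then in order three, and thereafter deduces ergodicity from recurrence.
These three parts are independent of each other, and they are combined at the end of the section.

\section{Recurrence and ergodicity of Weyl cocycles}

The letters $C$ and $c$ denote positive constants which may change from line to line.
If a cocycle is not recurrent, then after discarding a null set we obtain a set $A$ with $\mu(A)>0$ and a number $\delta_0>0$ so that for every $p\in X$
\begin{equation}\label{eq:sep}
|f(k,p)-f(l,p)|\geq\delta_0\quad\textup{whenever}\enspace k\neq l\enspace\textup{and}\enspace T^kp,\,T^lp\in A .
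\end{equation}
In degree two we shall use the following estimate, which goes back to Hardy and Littlewood \cite{HL}.

\begin{fact}[cf. \cite{FJK}, Theorem 6]\label{fact:hl}
Let $q$ be the denominator of a continued fraction convergent of $\theta$.
Then the classical Weyl cocycle of degree two satisfies
\begin{equation*}
|f(n,p)|\leq C(n/\sqrt q+\sqrt q)
\end{equation*}
for all $n\geq 0$ and $p\in\T^2$, with an absolute constant $C$.
\end{fact}

\begin{proposition}\label{prop:two}
For every irrational $\theta$ the classical Weyl cocycle of degree two is recurrent.
\end{proposition}

\begin{proof}
The phase $\phi(k)=\binom k2\theta+kx_1+x_2$ satisfies
\begin{equation*}
\phi(2l-1-k)-\phi(k)=(2l-1-2k)(x_1+(l-1)\theta).
\end{equation*}
If $x_1$ equals $b_l=\frac12-(l-1)\theta$, then the terms of $f(2l,p)$ cancel in pairs.
For $l\geq q$, partial summation and Fact \ref{fact:hl} bound the derivative of $f(2l,p)$ with respect to $x_1$ by $Cl^2/\sqrt q$.
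Another application of Fact \ref{fact:hl} gives an absolute constant $C_1$ with
\begin{equation}\label{eq:near}
|f(2l+k,p)|\leq C_1\sqrt q\quad\textup{if}\enspace l\geq q,\enspace\|x_1-b_l\|\leq q/l^2,\enspace 0\leq k<q .
\end{equation}

We fix an integer $J\geq 1$ and arrange that (\ref{eq:near}) applies to $J$ values of $l$ at once.
Put $K_1=0$, $M_i=2J(K_i+2)^2$, and $K_{i+1}=K_i+M_i$.
These numbers do not depend on $q$.
By Dirichlet's theorem there are integers $1\leq n_i\leq M_iq$ with $\|n_i\theta\|<1/(M_iq)$.
Since $\|n\theta\|>1/(2q)$ for $0<n<q$, we have $n_i\geq q$.
For $q\leq l_1<2q$ we put $l_{i+1}=l_i+n_i$, so that $l_i\leq(K_i+2)q$.
If $\|x_1-b_{l_J}\|<1/(M_Jq)$, then for every $i\leq J$
\begin{equation*}
\|x_1-b_{l_i}\|\leq\sum_{j=i}^J\frac1{M_jq}\leq\frac J{M_iq}\leq\frac q{l_i^2}.
\end{equation*}
As $l_1$ varies, the $q$ points $b_{l_J}$ have mutual distances greater than $1/(2q)$.
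Hence there is a set of points $p$ of measure $2/M_J$ for which $[0,(2K_J+5)q]$ contains $J$ disjoint intervals of $q$ integers on which $|f(\cdot,p)|\leq C_1\sqrt q$.

Suppose that (\ref{eq:sep}) holds.
By the ergodic theorem, for almost every $p$ and all large $q$, each interval of $q$ integers in $[0,(2K_J+5)q]$ contains at least $\mu(A)q/2$ times $k$ with $T^kp\in A$.
As $2/M_J$ is independent of $q$, for large $q$ some point has both properties.
We obtain $J\mu(A)q/2$ points with mutual distances at least $\delta_0$ in a disc of radius $C_1\sqrt q$.
A comparison of areas gives $J\leq C/(\mu(A)\delta_0^2)$ with an absolute constant $C$, whereas $J$ was arbitrary.
\end{proof}

We turn to higher degrees, in which neither this symmetry nor Fact \ref{fact:hl} is at our disposal.

\begin{proposition}\label{prop:three}
Every Weyl cocycle of order three is recurrent.
\end{proposition}

The proof requires four lemmas.
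Let $\mc C$ be the space of continuous paths $Z:[0,\infty)\longrightarrow\CC$ with $Z(0)=0$, with the topology of locally uniform convergence.
Integrals of smooth functions with respect to $dZ$ are defined by partial integration.
For $\lambda=(\lambda_1,\lambda_2)\in\CC^2$ we put
\begin{equation*}
F_{s,t}(\lambda)=F_{s,t}(\lambda,Z)=\int_s^t e^{i(\lambda_1u+\lambda_2u^2)}\,dZ(u).
\end{equation*}
This is an entire function of $\lambda$.
The formula $(B_\lambda Z)(t)=F_{0,t}(\lambda,Z)$ defines a continuous action $\{B_\lambda:\lambda\in\R^2\}$ on $\mc C$, and
\begin{equation}\label{eq:stat}
F_{s,t}(\lambda+\lambda',Z)=F_{s,t}(\lambda,B_{\lambda'}Z)\qquad(\lambda\in\CC^2,\ \lambda'\in\R^2).
\end{equation}
We write $\log^-x=\max(0,-\log x)$.

\begin{lemma}\label{lem:limit}
Suppose that some Weyl cocycle of order three is not recurrent.
Then there exist a probability measure $\PP$ on $\mc C$ which is invariant and ergodic under $\{B_\lambda\}$, a countable dense set $D\subset(0,1)$, and a constant $C_0$ with the following properties:
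\begin{enumerate}
\item $\EE\sup_{[0,1]}|Z|<\infty$.
\item For $s<t$ in $D$ the function $F_{s,t}$ has almost surely no zero in $\R^2$, and $\EE\log^-|Z(t)-Z(s)|<\infty$.
\item For every $s\in D$ and every rational $\delta\in(0,1-s)$ there is a point $t\in D$ with $\delta/2<t-s<\delta$ and $\EE\log^-|Z(t)-Z(s)|\leq C_0/\delta$.
\end{enumerate}
\end{lemma}

\begin{proof}
A pair of integers is determined up to order by its sum and its sum of squares.
Integration over $x_1$ and $x_2$ therefore gives
\begin{equation}\label{eq:four}
\int_X|f(n,p)|^4\,d\mu(p)\leq 2n^2 .
\end{equation}
Let $A$ and $\delta_0$ be as in (\ref{eq:sep}), and let $a(p)$ be the frequency of visits of $p$ to $A$.
We choose $a_0>0$ so that the invariant set $\{a\geq a_0\}$ has positive measure, and we let $\mu'$ be the normalised restriction of $\mu$ to this set.
We interpolate $f(\cdot,p)$ linearly and put $Z^N(t)=N^{-1/2}f(Nt,p)$ for real $N\geq1$.
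Let $\PP_N$ be the distribution of $Z^N$ under $\mu'$.
By (\ref{eq:four}) the fourth moment of $Z^N(t)-Z^N(s)$ is at most $C|t-s|^2$.
By Kolmogorov's criterion the family $\{\PP_N\}$ is tight, and the expectations of $\sup_{[0,1]}|Z^N|$ are bounded.
Let $\PP_\infty$ be a weak limit point of the averages $\frac1L\int_0^L\PP_{e^r}\,dr$ as $L\to\infty$.

Because of the averaging, $\PP_\infty$ is invariant under the maps $Z\mapsto r^{-1/2}Z(r\,\cdot)$, and it has stationary increments since $\mu'$ is $T$-invariant.
It is also invariant under $B_\lambda$.
Indeed, multiplying the sequence $f(T^kp)$ by $e^{i(\lambda_1k/N+\lambda_2k^2/N^2)}$ amounts to a translation of $(x_1,x_2)$ which tends to zero as $N\to\infty$.
This translation changes $\mu'$ by $o(1)$ in total variation, and it carries $Z^N$ to $B_\lambda Z^N$ up to an error $O(N^{-1/2})$ on bounded intervals.

Let $\psi\geq0$ be a continuous function on $\CC$ with compact support, and let $t_0>0$.
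The separation (\ref{eq:sep}) implies that
\begin{equation*}
\frac1N\sum_{0\leq k<Nt_0}\mathbf 1_A(T^kp)\,\psi(Z^N(k/N))\leq\frac4{\pi\delta_0^2}\int_\CC\psi+o(1).
\end{equation*}
By the ergodic theorem and tightness, the difference between the left side and $a(p)\int_0^{t_0}\psi(Z^N(t))\,dt$ tends to zero in probability.
Hence $\PP_\infty$-almost surely
\begin{equation}\label{eq:density}
\int_0^\infty\psi(Z(t))\,dt\leq\frac4{\pi\delta_0^2a_0}\int_\CC\psi
\end{equation}
for a countable dense family of such $\psi$, and then for all Borel functions $\psi\geq0$.

By scaling invariance, (\ref{eq:density}) shows that the decreasing function $t\mapsto\PP_\infty(|Z(1)|<t^{-1/2})$ is integrable.
Thus $\PP_\infty(|Z(1)|<\eta)=o(\eta^2)$ as $\eta\to0$.
Fix $s<t$.
For every real $\lambda$ the variable $F_{s,t}(\lambda)$ has the distribution of $\sqrt{t-s}\,Z(1)$.
For every $r$, the expected area of $\{\lambda\in\R^2:|\lambda|<r,\ |F_{s,t}(\lambda)|<\eta\}$ is therefore $o(\eta^2)$.
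If the smooth function $F_{s,t}$ has a zero with $|\lambda|<r$, then this area divided by $\eta^2$ has a positive lower limit.
By Fatou's lemma $F_{s,t}$ has almost surely no zero in $\R^2$.

By Fubini's theorem we can select an ergodic component $\PP$ of $\PP_\infty$ for the action $\{B_\lambda\}$ which satisfies (i) and (\ref{eq:density}), and so that for Lebesgue almost every pair $s<t$ the function $F_{s,t}$ has $\PP$-almost surely no real zero.
From (\ref{eq:density}) we obtain a constant $C_0$ with
\begin{equation*}
\int_0^1\EE\log^-|Z(t)-Z(s)|\,dt\leq C_0/4
\end{equation*}
for every $s$.
So for given $s$ and $\delta$ the inequalities in (iii) hold on a set of $t$ of positive measure.
A sequence of independent uniformly distributed points of $(0,1)$ now gives almost surely a suitable set $D$.
\end{proof}

Until the end of the proof of Proposition \ref{prop:three} we fix $\PP$ and $D$ as in this lemma.
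A measurable real function $h(\lambda)=h(\lambda,Z)$ on $\R^2\times\mc C$ will be called an \emph{integrable cocycle} if for every $\lambda'$ we have almost surely
\begin{equation*}
h(\lambda+\lambda',Z)=h(\lambda',Z)+h(\lambda,B_{\lambda'}Z)\quad\textup{for all}\enspace\lambda,
\end{equation*}
and if for every $v\in\R^2$ the supremum of $|h|$ on the segment $[0,v]$ is bounded by an integrable function.
Then $\chi(\lambda)=\EE h(\lambda)$ is a linear form, the \emph{slope} of $h$.

\begin{lemma}\label{lem:erg}
\begin{enumerate}
\item If $h$ is an integrable cocycle with slope $\chi$, then for every $v\in\R^2$ we have $h(rv)/r\to\chi(v)$ almost surely as $r\to\infty$.
For every parallelogram $\Pi$, the supremum of $|h-\chi|/n$ on the boundary of $n\Pi$ tends to zero in probability.
\item Let $H$ be the imaginary part of $F_{s,t}$ or of $F_{s,t}\overline{F_{s',t'}}$ on $\R^2$, with all times in $[0,1]$.
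Then the number of zeros of $H$ on a segment $[0,v]$ is integrable, if it is counted as $0$ in case that $H$ vanishes on the whole line $\R v$.
\end{enumerate}
\end{lemma}

\begin{proof}
(i) The limit of $h(rv)/r$ exists by the ergodic theorem for $B_v$.
The distribution of $h(rv+\lambda')-h(rv)$ does not depend on $r$, so the limit is invariant under every $B_{\lambda'}$ and hence equal to $\chi(v)$.
Every side of $n\Pi$ is a segment $[nv,nv+nv']$, and the second assertion follows from the first one for $v$ and $v'$ and the invariance of $\PP$.

(ii) The function $r\mapsto H(rv)$ extends to an entire function of exponential type at most $2(|v_1|+|v_2|)$.
Unless it vanishes identically, Jensen's formula bounds the upper density of its real zeros by a constant depending only on $v$.
The ergodic theorem for $B_v$ gives the assertion.
\end{proof}

For $s<t$ in $D$ let $\varphi_{s,t}$ be the continuous argument of $F_{s,t}(\lambda)/F_{s,t}(0)$ on $\R^2$ which vanishes at $0$.
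By (\ref{eq:stat}) and Lemma \ref{lem:erg} (ii) it is an integrable cocycle.
We write its slope as $\lambda\mapsto w(s,t)\cdot\lambda$, and we call $w(s,t)\in\R^2$ the \emph{winding vector}.
For $w=(w_1,w_2)$ and a real polynomial $Q(u)=Q_0+Q_1u+Q_2u^2$ we put
\begin{equation*}
\langle w,Q\rangle=Q_0+Q_1w_1+Q_2w_2 .
\end{equation*}
The next lemma places $w(s,t)$ in the interior of the convex hull of the arc $\{(u,u^2):s\leq u\leq t\}$.
It rests on the relation between mean motion and the Jensen function, which is classical for almost periodic functions \cite{JT}.

\begin{lemma}\label{lem:wind}
Let $s<t$ be in $D$, and let $w=w(s,t)$.
\begin{enumerate}
\item We have $\langle w,Q\rangle>0$ for every non-zero polynomial $Q$ of degree at most two which is non-negative on $[s,t]$.
In particular $s<w_1<t$.
\item For every $M$ there is an $\varepsilon(M)>0$, independent of $s$ and $t$, so that $\EE\log^-|Z(t)-Z(s)|\leq M$ implies $w_1-s\geq\varepsilon(M)$.
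\end{enumerate}
\end{lemma}

\begin{proof}
We claim that every real polynomial $Q$ of degree at most two satisfies
\begin{equation}\label{eq:jensen}
\EE\log\Bigl|\int_s^te^{-Q}\,dZ\Bigr|\geq\EE\log|Z(t)-Z(s)|-\langle w,Q\rangle .
\end{equation}
We may assume that $Q_0=0$, and we put $v=(Q_1,Q_2)$.
The function $h(z)=\log|F_{s,t}(zv)|$ is subharmonic on $\CC$ and harmonic near the real axis.
The expectation of its positive part is locally bounded, and $\EE h(0)$ is finite.
By the sub-mean value inequality $\EE|h|$ is integrable on every disc around $0$.
Let $\psi\geq0$ be a smooth function on $\R$ with compact support and integral one, and put
\begin{equation*}
U(y)=\int\psi(x)h(x+iy)\,dx,\qquad V(y)=\int\psi''(x)h(x+iy)\,dx .
\end{equation*}
The function $U$ is continuous, it is smooth near $0$, and $U''+V\geq0$ in the sense of distributions.
Hence
\begin{equation*}
U(1)\geq U(0)+U'(0)-\int_0^1(1-y)V(y)\,dy .
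\end{equation*}
By (\ref{eq:stat}) the distribution of $h(x+iy)$ does not depend on $x$.
So $\EE U(1)=\EE h(i)$, $\EE U(0)=\EE h(0)$, and $\EE V(y)=0$ for almost every $y$.
The Cauchy--Riemann equations give $U'(0)=\int\psi'(x)\varphi_{s,t}(xv)\,dx$, which has expectation $-w\cdot v$.
This proves (\ref{eq:jensen}).

Let $\omega$ be the modulus of continuity of $Z$ on $[0,1]$, so that $\EE\omega(\eta)\to0$ as $\eta\to0$.
On an interval of length at most $\eta$, the $dZ$-integral of a smooth monotone function with values in $[0,\gamma]$ has modulus at most $2\gamma\omega(\eta)$.
For $Q$ as in (i) we divide $[s,t]$ into a bounded number of intervals on which $Q$ is monotone, and which either have length at most $\eta$ or stay away from the zeros of $Q$.
It follows that $\EE|\int_s^te^{-LQ}\,dZ|\to0$ as $L\to\infty$.
By the concavity of the logarithm, the left side of (\ref{eq:jensen}) for $LQ$ tends to $-\infty$, and so $L\langle w,Q\rangle\geq1$ for large $L$.
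For $Q(u)=u-s$ the expectation above is at most $2\EE\omega(\eta)+2e^{-L\eta}\EE\omega(1)$, and then $L$ can be chosen depending only on $M$.
\end{proof}

The following lemma is the topological core of the argument.
It shows that points moving in the plane without collisions cannot wind around two of them in too many independent ways.

\begin{lemma}\label{lem:geod}
Let $a<b$ be in $D$, and let $t_1,\dots,t_4$ be distinct points of $D\cap(a,b)$.
Suppose that for each $i$ the three vectors $w(a,b)$, $w(a,t_i)$, $w(t_i,b)$ are distinct.
Then two of the four vectors $w(a,t_i)-w(a,b)$ are parallel.
\end{lemma}

\begin{proof}
Put $G_i=F_{a,t_i}/F_{a,b}$, so that $1-G_i=F_{t_i,b}/F_{a,b}$.
By Lemma \ref{lem:limit} (ii), almost surely $G_i$ maps $\R^2$ into $\CC\setminus\{0,1\}$ and
\begin{equation}\label{eq:nocoll}
G_i(\lambda)\neq G_j(\lambda)\quad\textup{for all}\enspace\lambda\in\R^2\enspace\textup{and}\enspace i\neq j .
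\end{equation}
The modular function is the universal covering of $\CC\setminus\{0,1\}$ by the upper half plane $\HH$.
Its deck group is the normal subgroup $\Gamma(2)$ of $\mathrm{PSL}_2(\Z)$, which has three classes of cusps.
The preimage of the real axis divides $\HH$ into the triangles of the Farey tessellation.
These triangles are the vertices of a tree, whose metric we denote by $\rho$.
Every end of the tree determines a point of $\R\cup\{\infty\}$.
An irrational point comes from only one end, and a ray leading to a cusp consists eventually of triangles with this cusp as a vertex.

We first consider a single index $i$.
Let $\tilde G_i:\R^2\longrightarrow\HH$ be a continuous lift of $G_i$, and let $\Delta(\lambda)$ be the triangle containing $\tilde G_i(\lambda)$.
On a common side we take the triangle which covers the half plane $\{\im z>0\}$.
Along a segment the triangle can change only at zeros of $\im G_i$, and it is constant along a line on which $G_i$ is real.
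By Lemma \ref{lem:erg} (ii) the supremum of $\rho(\Delta(0),\Delta(\lambda))$ over any segment is integrable.
The arguments of
\begin{equation}\label{eq:three}
G_i,\qquad 1-G_i,\qquad G_i/(1-G_i)
\end{equation}
change between $0$ and $\lambda$ by at most $\pi(\rho(\Delta(0),\Delta(\lambda))+1)$.
Their slopes are the differences of the three winding vectors, so we can fix $v\in\R^2$ on which none of these slopes vanishes.

By the subadditive ergodic theorem $\rho(\Delta(0),\Delta(nv))/n$ converges almost surely to a limit $\ell$, which is positive by the choice of $v$.
Consecutive vertices $\Delta(nv)$ have distance $o(n)$.
The geodesics from $\Delta(0)$ to $\Delta(nv)$ and to $\Delta((n+1)v)$ therefore share an initial part of length $\ell n-o(n)$.
Thus $\Delta(nv)$ converges to an end $\xi_i^+$ and has distance $o(n)$ from the ray to this end (this is the tree case of \cite{KM}).
In the same way $\Delta(-nv)$ converges to an end $\xi_i^-$.
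By stationarity its speed is also $\ell$, and $\rho(\Delta(-nv),\Delta(nv))/n\to2\ell$ in probability, so that $\xi_i^+\neq\xi_i^-$.
Both ends are irrational.
Indeed, on the union of the triangles around a cusp one of the arguments of $z$, $1-z$, $z/(1-z)$ is bounded, and a ray to this cusp would force one of the slopes of (\ref{eq:three}) to vanish on $v$.
So $\xi_i^+$ and $\xi_i^-$ are distinct irrational numbers.

Let $\gamma_i$ be the geodesic of the tree from $\xi_i^-$ to $\xi_i^+$.
We let $r_i(\lambda)$ be the distance from $\Delta(\lambda)$ to $\gamma_i$, and $h_i(\lambda)$ the signed distance along $\gamma_i$ from the projection of $\Delta(0)$ to the projection of $\Delta(\lambda)$.
For fixed $\lambda'$ we have $\rho(\Delta(nv),\Delta(nv+\lambda'))=o(|n|)$ almost surely, so the line through $\lambda'$ defines the same two ends.
Hence $h_i$ and $r_i-r_i(0)$ are integrable cocycles.
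The second one has slope zero, since the distribution of $r_i(\lambda)$ is independent of $\lambda$.
The slope $\chi_i$ of the first one satisfies
\begin{equation*}
|(w(a,t_i)-w(a,b))\cdot\lambda|\leq\pi|\chi_i(\lambda)|
\end{equation*}
for all $\lambda$, by the bound on the argument of $G_i$.
It is therefore given by a non-zero multiple of $w(a,t_i)-w(a,b)$.

Suppose now that the assertion is false.
Then $\Pi_{ij}=\{|\chi_i|\leq1,\ |\chi_j|\leq1\}$ is a parallelogram for all $i\neq j$.
By Lemma \ref{lem:erg} (i) we can fix a path $Z$ with all the properties above and a sequence of $n\to\infty$ along which
\begin{equation}\label{eq:track}
h_i=\chi_i+o(n)\quad\textup{and}\quad r_i=o(n)
\end{equation}
uniformly on the boundary of $n\Pi_{ij}$, for all $i\neq j$.

We claim that for suitable lifts the pairs $\xi_i^\pm$ and $\xi_j^\pm$ strictly alternate for some $i\neq j$.
By Hurwitz's theorem there are infinitely many reduced fractions $k/q$ with $|\xi_i^+-k/q|<1/(\sqrt5q^2)$.
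An element of $\mathrm{PSL}_2(\Z)$ sending $k/q$ to $\infty$ maps $\xi_i^\pm$ to points with distance
\begin{equation*}
\frac{|\xi_i^+-\xi_i^-|}{|q\xi_i^+-k|\,|q\xi_i^--k|},
\end{equation*}
and this exceeds $2$ for large $q$.
We choose such a cusp for each of the four indices.
Two of them, for $i$ and $j$ say, lie in the same class, and after a change of the lift $\tilde G_j$ they coincide.
We move this cusp to $\infty$.
Then both pairs bound intervals of length greater than $2$, and $z\mapsto z+2$ is a deck transformation.
We translate the shorter interval (either one, if the lengths agree) by an even integer so that its interior contains the right end point of the other one.
This proves the claim.
Changing the lifts does not affect (\ref{eq:track}).

The edges of $\gamma_i$ at distance $\lfloor n/2\rfloor$ from a fixed vertex of $\gamma_i$ correspond to two sides of Farey triangles.
Let $H_i^\pm$ be the closed hyperbolic half planes beyond them, towards $\xi_i^\pm$, and define $H_j^\pm$ likewise.
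For large $n$ these four half planes are disjoint and alternate cyclically.
The triangles in $H_j^\pm$ have distance at least $n/2-O(1)$ from $\gamma_i$, and vice versa.
By (\ref{eq:track}), for large $n$ the map $\tilde G_i$ avoids $H_j^+\cup H_j^-$ on the whole boundary of $n\Pi_{ij}$, and it sends the side $\{\chi_i=\pm n\}$ into $H_i^\pm$.
The same holds with $i$ and $j$ interchanged.

Let $\Phi$ be a homeomorphism of $\HH$ onto the cross
\begin{equation*}
\{|\re z|<2,\ |\im z|<1\}\cup\{|\re z|<1,\ |\im z|<2\}
\end{equation*}
which maps $H_i^\pm$ onto the arms $\{\pm\re z\geq1\}$ and $H_j^\pm$ onto the arms $\{\pm\im z\geq1\}$.
The real part of $\Phi\circ\tilde G_i-\Phi\circ\tilde G_j$ has the sign $\pm$ on the side $\{\chi_i=\pm n\}$, and its imaginary part has the sign $\pm$ on the side $\{\chi_j=\pm n\}$.
By the Poincar\'e--Miranda theorem this function has a zero in $n\Pi_{ij}$, which contradicts (\ref{eq:nocoll}).
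\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:three}]
Suppose that the cocycle is not recurrent.
Let $P=(P_1,P_2)$ be the winding vector of some pair in $D$, and put $\kappa=P_2-P_1^2=\langle P,(u-P_1)^2\rangle$.
Lemma \ref{lem:wind} (i) gives $\kappa>0$.
If $w(a,b)=P$, then the same lemma for $(u-a)(b-u)$ gives $\kappa<(P_1-a)(b-P_1)$, and thus $a+\kappa<P_1<b$.

We choose rational numbers $\kappa/2\geq\delta_1>\delta_2>\delta_3>\delta_4>0$ with $\delta_{i+1}<\varepsilon_i/4$, where $\varepsilon_i=\varepsilon(C_0/\delta_i)$.
Thereafter we choose $a<b$ in $D$ with $w(a,b)=P$ so that $b-a$ exceeds the infimum over all such pairs by less than $\delta_4/2$.
By Lemmas \ref{lem:limit} (iii) and \ref{lem:wind} (ii) there are $t_i\in D$ with
\begin{equation*}
\delta_i/2<t_i-a<\delta_i\quad\textup{and}\quad w_1(a,t_i)-a\geq\varepsilon_i .
\end{equation*}
The choice of $(a,b)$ implies that $w(t_i,b)\neq P$.
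Both of these vectors have first coordinate greater than $t_i$, so they differ from $w(a,t_i)$.

We use the affine coordinates $(x,y)=(\langle w,u-a\rangle,\langle w,(u-a)^2\rangle)$ in the plane of the vectors $w$.
The coordinates of $P$ satisfy $0<x_P<1$ and $y_P>\kappa$.
Those of $w(a,t_i)$ satisfy $\varepsilon_i\leq x_i<\delta_i$ and $0<y_i<\delta_ix_i$, by Lemma \ref{lem:wind} (i) for $(u-a)^2$ and $(u-a)(t_i-u)$.
Hence the line through $P$ and $w(a,t_i)$ meets the axis $\{y=0\}$ at
\begin{equation*}
\frac{x_iy_P-y_ix_P}{y_P-y_i}\in(x_i/2,2x_i)\subset(\varepsilon_i/2,2\delta_i).
\end{equation*}
These four intervals are disjoint.
So the points $t_i$ and the four lines through $P$ are distinct, in contradiction to Lemma \ref{lem:geod}.
\end{proof}

It remains to pass from recurrence to ergodicity.
Here only the last two coordinates are needed.

\begin{proposition}\label{prop:erg}
Let $f(n,p)$ be a recurrent Weyl cocycle of order two, and suppose that $T$ is ergodic and
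\begin{equation}\label{eq:large}
\limsup_{j\to\infty}\mu\{p:|f(j,p)|\geq j^{1/4}\}>0 .
\end{equation}
Then $\mathbf T_f$ is ergodic.
\end{proposition}

We write $p+(u,v)=(y,x_1+u,x_2+v)$ for $p=(y,x_1,x_2)$.
Then for $n\geq0$
\begin{equation}\label{eq:shear}
\begin{split}
T^n(p+(u,v))&=T^np+(u,v+nu),\\
f(n,p+(u,v))&=e(v)\sum_{k=0}^{n-1}e(ku)f(T^kp).
\end{split}
\end{equation}
We fix $m=200$, and we call a pair $(n,p)$ with $n\geq1$ \emph{flat} if
\begin{equation*}
\Bigl|\sum_{k=0}^{n-1}(k/n)^rf(T^kp)\Bigr|\leq n^{1/m}\quad\textup{for}\enspace r=0,1,\dots,2m .
\end{equation*}
Two lemmas are needed.
The first one says that a return which is not flat can be opened by a very small change of $x_1$.

\begin{lemma}\label{lem:open}
There is a constant $c_0>0$ with the following property.
If $n$ is large enough, $|f(n,p)|\leq1$, and $(n,p)$ is not flat, then there is a number $0<\sigma\leq Cn^{-1/(2m^2)}$ so that
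\begin{equation*}
c_0\leq|f(n,p+(u,0))|\leq3
\end{equation*}
on at least one half of the interval $|u|\leq\sigma/n$.
\end{lemma}

\begin{proof}
We expand $f(n,p+(s/n,0))=\sum_{r\geq0}b_rs^r$.
By (\ref{eq:shear}) we have $|b_r|\leq(2\pi)^rn/r!$, and by assumption $|b_0|\leq1$ and $|b_r|\geq cn^{1/m}$ for some $1\leq r\leq2m$.
Put $M=2m^2$, and define $\sigma>0$ by $\sum_{r=1}^M|b_r|\sigma^r=1$.
Then $\sigma\leq Cn^{-1/M}$, and the terms with $r>M$ contribute at most $Cn\sigma^{M+1}=o(1)$ for $|s|\leq\sigma$.
The moduli of the coefficients of $\sum_{r=0}^Mb_r\sigma^rs^r$ have a sum between $1$ and $2$.
Such polynomials form a compact family which does not contain zero.
So there is a constant $c_0>0$ for which each of them has modulus between $2c_0$ and $2$ on at least one half of $[-1,1]$.
\end{proof}

The second lemma says that flat returns occur at very few places in the plane.

\begin{lemma}\label{lem:flat}
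For every $p\in X$ and every integer $N\geq1$ the set
\begin{equation*}
\{f(k,p):0\leq k<N\enspace\textup{and}\enspace(n,T^kp)\enspace\textup{is flat for some}\enspace N\leq n<2N\}
\end{equation*}
can be covered by $CN^{4/m}$ unit discs.
\end{lemma}

\begin{proof}
Let $k$ and $n$ be as in the statement, and put $l=k+n<3N$.
For every polynomial $Q$ of degree at most $2m$ flatness gives
\begin{equation}\label{eq:flat}
\Bigl|\sum_{k\leq i<l}Q(i/N)f(T^ip)\Bigr|\leq CN^{1/m}\max_{[0,3]}|Q| .
\end{equation}
Let $(k',l')$ be a second pair of this kind with $|k-k'|\leq H$ and $|l-l'|\leq H$, where $H=N^{1-1/m}$.
Let $Q$ be the polynomial of degree $2m-1$ so that $Q-1$ has a zero of order $m$ at $k/N$ and $Q$ has a zero of order $m$ at $l/N$.
Its coefficients are bounded, because $1\leq(l-k)/N<2$.
We subtract the sums in (\ref{eq:flat}) for the two pairs.
Only indices between $k$ and $k'$ or between $l$ and $l'$ remain, and there $Q(i/N)$ differs from $1$ and $0$, respectively, by at most $C(H/N)^m=C/N$.
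Hence $|f(k,p)-f(k',p)|\leq CN^{1/m}$.
The range of $(k,l)$ is covered by $CN^{2/m}$ squares of side $H$, and so the set is covered by $CN^{2/m}$ discs of radius $CN^{1/m}$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{prop:erg}]
The maps $p\mapsto p+(0,v)$ preserve $\mu$, commute with $T$, and multiply the cocycle by $e(v)$.
The closed subgroup $E(f)$ is thus invariant under rotations, and by Fact \ref{fact:sc} it suffices to exclude that $E(f)=\{0\}$.
In that case there is a set $B$ of positive measure with
\begin{equation}\label{eq:gap}
|f(n,p)|\notin[c_0,3]\quad\textup{whenever}\enspace p,\,T^np\in B .
\end{equation}

We apply Lebesgue's differentiation theorem first in $x_2$ and then in $x_1$.
It gives numbers $v_0,u_0>0$ and a set $G$ of positive measure so that for $p\in G$ and $0<u_1\leq u_0$ the set $B$ fills at least $9/10$ of the rectangle $p+[-u_1,u_1]\times[-v_0,v_0]$.
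We claim that for all large $n$
\begin{equation}\label{eq:allflat}
p\in G,\enspace T^np\in G,\enspace|f(n,p)|\leq1\quad\Longrightarrow\quad(n,p)\enspace\textup{is flat}.
\end{equation}
Otherwise we take $\sigma$ from Lemma \ref{lem:open} and consider the pairs $(u,v)$ with $|u|\leq\sigma/n$ and $|v|\leq v_0$.
The proportion of those with $p+(u,v)\notin B$ is at most $1/10$.
By (\ref{eq:shear}) the proportion with $T^n(p+(u,v))\notin B$ is at most $1/10+\sigma/v_0$, and the proportion with $|f(n,p+(u,v))|\notin[c_0,3]$ is at most $1/2$.
For large $n$ some pair remains, in contradiction to (\ref{eq:gap}).

Next we show that the range of the cocycle is very small, by counting last visits as in the theorem of Kesten, Spitzer, and Whitman (cf. \cite{Sp}).
For $L\subset X$ let $\mc N_L(N,p)$ be the least number of unit discs which cover $\{f(k,p):0\leq k<N,\ T^kp\in L\}$.
We divide $\CC$ into cells, the translates of $\Omega=[0,\frac12)^2$ by $\frac12\Z^2$.
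Modulo this lattice, $\mathbf T_f$ preserves the product probability measure $\tilde\mu$ on $X\times\Omega$.
Let $r$ be the first return time of the skew product $\mathbf T_f$ itself to $G\times\Omega$, and put $r=0$ on $(X\setminus G)\times\Omega$.
As the cocycle is recurrent, $r$ is finite almost everywhere.
At the $k$-th point of the reduced orbit of $(p,z)$, if $T^kp\in G$, the value of $r$ is the time until the next visit to $G$ at which $z+f(\cdot,p)$ lies in the same cell as $z+f(k,p)$.

The times $0\leq k<N$ with $N\leq r<2N$ belong to distinct cells.
For large $N$, by (\ref{eq:allflat}) and Lemma \ref{lem:flat} there are at most $CN^{4/m}$ of them.
Integration gives $\tilde\mu\{N\leq r<2N\}\leq CN^{4/m-1}$.
Since $r$ is finite, a dyadic summation yields $\tilde\mu\{r\geq N\}\leq CN^{4/m-1}$ for all $N\geq1$.
The number of cells occupied at the visits to $G$ before time $N$ equals the number of $0\leq k<N$ with $r\geq N-k$.
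Therefore
\begin{equation*}
\int_X\mc N_G(N,p)\,d\mu(p)\leq\sum_{n=1}^N\tilde\mu\{r\geq n\}\leq CN^{4/m}.
\end{equation*}
We choose $\varepsilon>0$ so that the upper limit in (\ref{eq:large}) exceeds $4\varepsilon$.
By ergodicity some finite union $L=\bigcup_{i=0}^IT^{-i}G$ has measure greater than $1-\varepsilon$, and $|f|\leq1$ implies that also
\begin{equation}\label{eq:range}
\int_X\mc N_L(N,p)\,d\mu(p)\leq CN^{4/m}.
\end{equation}

Finally we show that (\ref{eq:range}) is incompatible with the rotational symmetry.
There are arbitrarily large $j$ for which the set
\begin{equation*}
L_j=L\cap T^{-j}L\cap\{p:|f(j,p)|\geq j^{1/4}\}
\end{equation*}
has measure at least $2\varepsilon$.
Put $N=j^5$.
On a set of measure at least $\varepsilon$, at least $\varepsilon N$ of the times $0\leq k<N$ satisfy $T^kp\in L_j$.
By (\ref{eq:range}) we have in addition $\mc N_L(2N,p)\leq CN^{4/m}$ on a subset of measure at least $\varepsilon/2$.
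For these $p$ and $k$ the differences $f(j,T^kp)=f(k+j,p)-f(k,p)$ are covered by $CN^{8/m}=Cj^{1/5}$ unit discs around Gaussian integers.
Hence for each such $p$ there is a Gaussian integer $z$ with $j^{1/4}-1\leq|z|\leq j+1$ and
\begin{equation}\label{eq:often}
\frac1N\sum_{k=0}^{N-1}\psi_z(T^kp)\geq cj^{-1/5},\qquad\psi_z(p)=\max(0,2-|f(j,p)-z|).
\end{equation}

The average $\bar\psi_z(p)=\int_0^1\psi_z(p+(0,v))\,dv$ is at most $C/|z|\leq Cj^{-1/4}$.
The bounded function $h=\psi_z-\bar\psi_z$ has average zero in $x_2$, and it is Lipschitz in $x_1$ with constant $Cj^2$.
For $k\geq1$ we obtain from (\ref{eq:shear}) that
\begin{align*}
\int_Xh(T^kp)h(p)\,d\mu&=\int_Xk\int_0^{1/k}h(T^kp+(u,ku))\,h(p+(u,0))\,du\,d\mu\\
&=\int_X\int_0^1h(T^kp+(0,v))\,h(p)\,dv\,d\mu+O(j^2/k)=O(j^2/k).
\end{align*}
The mean square of $\frac1N\sum_{k<N}h\circ T^k$ is thus $O(j^2N^{-1}\log N)$.
By Chebyshev's inequality, outside a set of measure $O(j^{9/2}N^{-1}\log N)=o(1)$ this mean is at most $j^{-1/4}$ simultaneously for all the $O(j^2)$ points $z$.
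Then the left side of (\ref{eq:often}) is $O(j^{-1/4})$, which is a contradiction for large $j$.
\end{proof}

We can now put the three propositions together.

\begin{proof}[Proof of the Main Theorem]
Every Weyl cocycle of order two satisfies $\int|f(j,p)|^2\,d\mu=j\int|g|^2\,d\nu$.
If $g$ does not vanish almost everywhere, then by the Paley--Zygmund inequality the condition (\ref{eq:large}) follows from
\begin{equation}\label{eq:L4}
\liminf_{j\to\infty}j^{-2}\int_X|f(j,p)|^4\,d\mu(p)<\infty .
\end{equation}
In order three this holds by (\ref{eq:four}), and assertion (ii) follows from Propositions \ref{prop:three} and \ref{prop:erg}.
It contains assertion (i) for $d\geq3$.
For $d=2$ we obtain (\ref{eq:L4}) from Fact \ref{fact:hl} with $j=q$, and we apply Propositions \ref{prop:two} and \ref{prop:erg}.

For (iii) we consider the Weyl cocycle of order three with $\tau\equiv0$.
Its first torus coordinate $\theta$ is invariant, and on the fibre over $\theta$ we have the cocycle of order two with $\tau\equiv\theta$.
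By Proposition \ref{prop:three} the whole skew product is conservative, and hence so is its restriction to almost every fibre.
By (\ref{eq:four}) and Fatou's lemma, (\ref{eq:L4}) holds on almost every fibre.
The base transformation on the fibre is the product of $R$ and the classical transformation of $\T^2$, which for irrational $\theta$ is ergodic with the eigenvalues $e(k\theta)$, $k\in\Z$.
As $R$ has only countably many eigenvalues, the product is ergodic for all but countably many $\theta$.
Proposition \ref{prop:erg} completes the proof.
\end{proof}

\begin{proof}[Proof of the Corollary to the Main Theorem]
Let $\mathbf T_f$ be conservative and ergodic.
By Hopf's ratio ergodic theorem, for almost every $(p,z)$ the sequence $z+f(n,p)$, $n\geq1$, visits all rectangles with rational corners infinitely often, with frequencies proportional to their areas.
By approximation the same holds for all discs.
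This property is invariant under translations and rotations of $\CC$, so it depends neither on $z$ nor on the last coordinate of $p$.

For $\theta=d!\,\alpha$ the passage from the coefficients $(a_1,\dots,a_{d-1})$ in (\ref{eq:weyl}) to the coordinates $(x_1,\dots,x_{d-1})$ in (\ref{eq:classical}) is a surjective affine map of $\T^{d-1}$, which preserves the Haar measure.
Thus assertion (i) gives the ratio limit and the density for almost all coefficients.
The set of coefficients with dense sums is a $G_\delta$-set of full measure, and so it is residual.
The weighted sums are obtained from assertion (iii) with $\theta=2a_2$ and $x_1=a_1+a_2$.
\end{proof}

\end{document}
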